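\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[alwaysadjust]{paralist}
\numberwithin{equation}{section}

\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}

\begin{document}

\title{Small eigenvalues and small subsurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Lambda_k(S)$ be the infimum of the first Dirichlet eigenvalues of the subsurfaces of Euler characteristic at least $-k$ in a closed Riemannian surface $S$.
For $2\le k\le-\chi(S)$, we show that $S$ has $O(|\chi(S)|/\log^3k)$ eigenvalues up to $\Lambda_k(S)$.
This order is optimal for $k$ up to a power of $|\chi(S)|$.
The proof also shows that the multiplicity of $\lambda_1$ is $O(g/\log^3g)$ for every Riemannian metric on a closed surface of genus $g$.
\end{abstract}

\maketitle

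\section{Introduction}

The topology of a surface restricts the low part of its spectrum, whatever the metric.
Let $S$ be a closed and connected Riemannian surface, orientable or not, with $n=-\chi(S)>0$.
Write
\[ 0=\lambda_0<\lambda_1\le\lambda_2\le\dots \]
for the eigenvalues of its Laplacian, with multiplicities, and $N(\lambda)$ for the number of $j$ with $\lambda_j\le\lambda$.

Buser \cite{Bu} found hyperbolic surfaces with $n$ arbitrarily small eigenvalues by pinching a decomposition into pairs of pants.
Otal and Rosas \cite{OR} proved that $\lambda_n>1/4$ for all hyperbolic metrics.
Ballmann, Matthiesen, and Mondal \cite{BMM1} obtained, for all Riemannian metrics,
\begin{equation}\label{bmm}
  \lambda_n>\Lambda(S),
\end{equation}
where $\Lambda(S)$ is the infimum of the first Dirichlet eigenvalues of the discs, annuli, and cross caps in $S$.
This was extended to surfaces of finite type in \cite{BMM2} and to pseudo-Laplacians in \cite{BMP}, and $\Lambda(S)$ was studied in \cite{BMM3}.
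For hyperbolic surfaces with large systole, there are fewer than $n$ eigenvalues up to $1/4$; see \cite{Ja,FP}.

By Buser's examples, the index $n$ in \eqref{bmm} cannot be lowered in general.
To estimate the earlier eigenvalues, one has to admit more complicated subsurfaces.
By a \emph{subsurface} we mean a compact and connected subsurface $F$ with smooth non-empty boundary, and we denote its first Dirichlet eigenvalue by $\lambda_0(F)$.
For integers $0\le k\le n$, set
\begin{equation}
  \Lambda_k(S)=\inf\{\lambda_0(F)\mid-\chi(F)\le k\},
\end{equation}
so that $\Lambda_0(S)=\Lambda(S)$.
We claim no novelty for these constants, nor for the observation that the nodal argument of \cite{OR,BMM1} applies to them with the index $n-k$; compare \cite{BMM3}.
We determine the correct order of the index.
Here and below, $C$ and $c$ denote positive universal constants, which may change from line to line.

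\begin{thm}\label{main}
Let $S$ be a closed surface with $n=-\chi(S)>0$.
\begin{compactenum}[1)]
\item For every Riemannian metric on $S$ and all $0\le k\le n$,
\[ \lambda_j>\Lambda_k(S)\quad\text{whenever}\quad j\ge\frac{Cn}{\log^3(k+2)}. \]
\item If $2\le k\le n^{1/60}$, then $S$ carries a Riemannian metric with at least $cn/\log^3k$ eigenvalues $\le\Lambda_k(S)$.
\end{compactenum}
\end{thm}

The first part is a special case of an estimate which holds at all heights of the spectrum.
Let $P_k(\lambda)$ be the largest number of pairwise disjoint subsurfaces $F$ with $-\chi(F)\le k$ and $\lambda_0(F)<\lambda$.
It vanishes precisely for $\lambda\le\Lambda_k(S)$.
By the min-max principle, it is at most the number of eigenvalues $<\lambda$.

\begin{thm}\label{count}
For every Riemannian metric on $S$, all $0\le k\le n$, and all $\lambda\ge0$,
\[ P_k(\lambda)\le N(\lambda)\le C\Big(\frac{n}{\log^3(k+2)}+(k+1)P_k(\lambda)\Big). \]
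\end{thm}

Thus Buser's mechanism is the only way of coming within a constant factor of the bound in \eqref{bmm}.
Namely, if $N(\lambda)\ge\epsilon n$ and $n$ is large, then $S$ contains $c(\epsilon)n$ disjoint subsurfaces $F$ with $-\chi(F)\le\exp(C\epsilon^{-1/3})$ and $\lambda_0(F)<\lambda$.

Since $P_k(\lambda_j)\le j$, the choice $k=\lfloor\sqrt{n/j}\rfloor$ gives the following

\begin{cor}\label{mult}
For every Riemannian metric on $S$ and all $1\le j\le n$, the multiplicity of $\lambda_j$ is at most $Cn/\log^3(2n/j)$.
\end{cor}

To our knowledge, this is the first sublinear bound for arbitrary metrics.
After the work of Cheng \cite{Ch} and Besson \cite{Be}, the best general bound for $\lambda_1$ was S\'evennec's $n+5$ \cite{Se}.
Letrouit and Machado \cite{LM} obtained $O(n/\log\log n)$ under pinched negative curvature and a lower bound on the injectivity radius.
He, Wu, and Zhang \cite{HWZ} gave bounds for hyperbolic surfaces in terms of the number of short geodesics.
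The model for \cite{LM} is the bound $O(\nu/\log\log\nu)$ of Jiang, Tidor, Yao, Zhang, and Zhao \cite{JTYZZ} for graphs of bounded degree with $\nu$ vertices, which was improved in \cite{MRS} to $\nu/\log^{1/5-o(1)}\nu$ for regular graphs.
Theorem~\ref{count} sharpens these bounds as well.

\begin{cor}\label{graph}
The second adjacency eigenvalue of a connected graph with $\nu\ge2$ vertices and degrees at most $d$ has multiplicity $O_d(\nu/\log^3\nu)$.
\end{cor}

Our constants are large, and for $k=0$ we do not recover the optimal constant in \eqref{bmm}.
We do not claim that the corollaries are sharp.
The examples of Colbois and Colin de Verdi\`ere \cite{CC} have multiplicity of order $\sqrt n$.

The proof does not use nodal sets.
Since $N(\lambda)$ is the number of non-positive directions of a quadratic form, we are free to choose the $L^2$-norm in which we diagonalize that form.
We cover $S$ by cells and choose the norm so that a local density of states has a prescribed value $R^{-3}$ in each cell.
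This forces Green functions to concentrate on $e^{CR}$ cells, and then the local density controls the global one.
The idea of setting aside a few unstable regions and counting locally elsewhere comes from \cite{JTYZZ,LM}.
The use of positivity in Lemma~\ref{flux} is related to Gou\"ezel's estimate of Green functions on spheres \cite{Go}, and the iteration which follows it is in the spirit of Agmon and De Giorgi.

\section{Cells and Harnack inequalities}

Fix $S$, $k$, and $\lambda$ as in Theorem~\ref{count}, and set $p=P_k(\lambda)$ and
\[ Q(f)=\int_S(|\nabla f|^2-\lambda f^2). \]
We call an open set $U\subseteq S$ \emph{stable} if $Q\ge0$ on $H^1_0(U)$.
Betti numbers are taken modulo $2$.
If $b_1(U)\le k+1$, then $U\ne S$, and each component of $U$ is exhausted by subsurfaces with $-\chi\le k$.
Hence there are at most $p$ pairwise disjoint unstable open sets with $b_1\le k+1$.

\begin{lem}\label{geom}
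There are a finite set $\Sigma\subseteq S$, a complete conformal metric $g$ on $S\setminus\Sigma$, and a compact set $T\subseteq S\setminus\Sigma$ such that, with respect to $g$:
\begin{compactenum}[1)]
\item The injectivity radius is at least $1000$, the curvature is at most $10^{-8}$ in absolute value, and all balls of radius $30$ are stable.
\item The components of $S\setminus T$, called \emph{necks}, are stable discs and annuli.
The boundary of $T$ consists of closed geodesics of length at most $C$ and has an embedded tubular neighborhood of radius $100$.
\item The $1$-neighborhood of $T$ has area at most $C(n+p)$.
\end{compactenum}
\end{lem}

\begin{proof}
Let $g_0$ be the conformal hyperbolic metric on $S$.
For as long as possible, choose successively disjoint unstable embedded $g_0$-balls, each with radius at most twice the infimum of the radii available at that step.
There are at most $p$ steps.
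Let $\Sigma$ be the set of centers.
The center of any unstable embedded $g_0$-ball of radius $r$ is then within distance $3r$ of $\Sigma$.

The complete conformal hyperbolic metric on $S\setminus\Sigma$ has area at most $2\pi(n+p)$.
Fix a small universal $\rho_0>0$.
On the cusps, and on the collars of the simple closed geodesics of length at most $\rho_0/4$, let $\rho$ be the length of the horocycle or equidistant circle through a point.
By the collar lemma, the regions $\{\rho\le4\rho_0\}$ are embedded and disjoint, and there are at most $C(n+p)$ of them.
Multiply lengths by a fixed smooth positive function of $\rho$ which equals $\rho_0/\rho$ for $\rho\le\rho_0$ and $1$ for $\rho\ge2\rho_0$.
The regions $\{\rho<\rho_0\}$ become flat cylinders, half-cylinders, and M\"obius bands, and the new metric has universally bounded geometry.
Let $g$ be a large universal multiple of it.
Then the bounds on curvature and injectivity radius hold.
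Moreover, for each $x$ there is a conformal embedding $\varphi$ of the unit disc into $S\setminus\Sigma$ with $\varphi(0)=x$ and $B(x,30)\subseteq\varphi(\{|z|<1/100\})$.

Lift $\varphi$ to a univalent map into the Poincar\'e disc covering $(S,g_0)$, fixing $0$, and let $a\le1$ be the modulus of its derivative at $0$.
By Koebe's theorems, its image contains $\{|z|<a/4\}$, and it maps $\{|z|<1/100\}$ into $\{|z|<a/50\}$.
Thus $B(x,30)$ lies in a $g_0$-ball about $x$ whose fourfold enlargement is embedded and misses $\Sigma$.
Such a ball is stable.
This proves 1).

Cut the flat M\"obius bands along their cores.
If one of the flat cylinders or half-cylinders is unstable, start at a boundary circle and cut along the parallel circle which splits off an annulus with first Dirichlet eigenvalue $\lambda$, in the original metric.
Continue with the remainder.
The two pieces adjacent to such a cut form an unstable annulus, so there are at most $2p$ of these cuts.
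We end with at most $C(n+p)$ stable cylinders and half-cylinders.
From those of length greater than $1000$, remove a collar of width $200$ at each boundary circle, and fill in the points of $\Sigma$.
The resulting sets are stable, since points have capacity zero.
Let $T$ be the complement of their union.
\end{proof}

Until the end of Section~\ref{secend}, distances and integrals refer to $g$.
The Dirichlet integral is conformally invariant, so $Q$ is the form of
\[ H=\Delta_g-W,\qquad W\ge0, \]
where $\Delta_g$ is the positive Laplacian and $W$ is smooth.
We have no upper bound on $W$.
For bounded $V$ with compact support in $S\setminus\Sigma$, we write $Q_V(f)=Q(f)+\int Vf^2$.
Equations for $H+V$ are understood on $S$, in the weak sense given by $Q_V$.

Let $x_1,\dots,x_m$ be a maximal $1$-separated subset of $T$.
Then $m\le C(n+p)$.
We call the indices $1,\dots,m$ \emph{cells} and set
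\[ D_i=\bar B(x_i,1),\quad B_i=B(x_i,3),\quad \nu_i=1_{D_i}/|D_i|,\quad [f]_i=\int f\nu_i. \]
The ball $B(x_i,30)$ meets at most one neck, and in a connected set.
Let $U_i$ be the union of the ball and that neck, if there is one.
The $U_i$ cover $S$.
For a set $J$ of cells, let $U_J=\bigcup_{i\in J}U_i$, and let $J^+$ be the set of $i$ with $\bar U_i\cap\bar U_J\ne\emptyset$.
Each neck is contained in $U_J$ or disjoint from it, and
\begin{equation}\label{size}
  \bar U_J\subseteq U_{J^+},\qquad |J^+|\le C|J|,\qquad b_1(U_J)\le C|J|.
\end{equation}
For the last inequality, add the balls and necks one at a time and use the Mayer--Vietoris sequence.
Each of them meets at most $C$ others, in connected sets.

\begin{lem}\label{ims}
There is a universal $\tau\ge1$ such that $V_Z=\frac\tau2\sum_{i\in Z}1_{B_i}$ satisfies:
\begin{compactenum}[1)]
\item If $Z$ is the set of all cells, then $Q_{V_Z}$ is positive definite on $H^1(S)$.
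\item There is a set $Z$ of at most $Ckp$ cells such that $Q_{V_Z}$ is positive definite on $H^1_0(U_J)$ whenever $|J|\le ck$.
\end{compactenum}
\end{lem}

\begin{proof}
Given $Z$, choose functions with $\zeta_0^2+\sum_{i\in Z}\zeta_i^2=1$ and universally bounded gradients such that, for $i\in Z$, $\zeta_i$ is supported in $B_i$ and $\zeta_0=0$ on $B(x_i,2)$.
The IMS formula $Q(f)=\sum Q(\zeta_if)-\sum\int|\nabla\zeta_i|^2f^2$ and the stability of the $B_i$ give, for large $\tau$,
\[ Q_{V_Z}(f)\ge Q(\zeta_0f)+\sum_{i\in Z}\int_{B_i}f^2. \]
In case 1), $\zeta_0f$ is supported in the necks.
The claim follows by taking for $f$ the positive ground state of $Q_{V_Z}$.

For 2), choose $c'$ such that $|J|\le c'k$ implies $b_1(U_J)\le k$.
Take a maximal family of such sets $J$ whose $U_J$ are unstable and pairwise disjoint.
It has at most $p$ members.
Let $Z$ be the union of the corresponding sets $J^+$.
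By maximality, $U_J$ is stable whenever $|J|\le c'k$ and $J\cap Z=\emptyset$.
If now $|J^+|\le c'k$ and $f\in H^1_0(U_J)$, then $\zeta_0f$ lives on the disjoint union of $U_{J^+\setminus Z}$ and some necks.
Hence $Q_{V_Z}(f)\ge0$.
Apply this to $J^+$ in place of $J$ and use strict domain monotonicity.
\end{proof}

The next two sections are devoted to the following estimate.

\begin{prop}\label{prop}
There is a universal $M_0$ with the following property.
If $M\ge M_0$ and $Q_{V_Z}$ is positive definite on $H^1_0(U_J)$ whenever $|J|\le M$, then
\[ N(\lambda)\le C\big(m/\log^3M+|Z|\big). \]
\end{prop}

We will need local estimates which do not depend on $W$.
A \emph{weight} is a function $t=\sum t_i1_{B_i}$ with $0\le t_i\le\tau$.
Note that $0\le t\le C$.

\begin{lem}\label{harn}
Let $t$ be a weight, $1\le r\le25$, and let $w\ge0$ satisfy $(H+t)w\ge0$ on $B(x_i,r+1)$.
\begin{compactenum}[1)]
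\item We have $\|w\|_{L^6(B(x_i,r))}\le C\inf_{B(x_i,r)}w$.
\item Let $r=2$ and $B=B(x_i,2)$.
Suppose that $w>0$ and $f\ge0$ belong to $H^2_{\rm loc}(B)$ and that $Hf\le\xi$ on $B$.
Then
\[ f\le C\big(\|f\|_{L^2(B)}+\|\xi\|_{L^2(B)}\big)\,w/[w]_i\quad\text{on $D_i$}. \]
\end{compactenum}
\end{lem}

\begin{proof}
1) Since $W\ge0$, we have $(\Delta_g+C)w\ge0$.
The claim is the weak Harnack inequality in dimension two \cite[Theorem 8.18]{GT}.
By truncation, it applies also to Green functions.

2) Normalize $\inf_Bw=1$, so that $[w]_i$ and $\|w\|_{L^6(B)}$ are at most $C$.
Then $v=f/w+\|\xi\|_{L^2}$ satisfies
\[ -\operatorname{div}(w^2\nabla v)=wHf-fHw\le w\xi+twf\le bv, \]
where $b=Cw^2+w|\xi|/\|\xi\|_{L^2}$, the second term being omitted if $\xi=0$.
We have $\|b\|_{L^{3/2}}\le C$.
Test with $\zeta^2v^{2q-1}$, for $q\ge1$ and a cut-off function $\zeta$.
Since $w\ge1$, the inequalities of Sobolev and H\"older give
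\[ \|\zeta v^q\|_{L^{12}}^2\le C\int w^2|\nabla(\zeta v^q)|^2
   \le Cq(1+\|\nabla\zeta\|_\infty^2)\|v^q\|^2_{L^6(\operatorname{supp}\zeta)}. \]
Moser's iteration bounds the supremum of $v$ on a ball by its $L^6$-norm on a larger ball.
The usual interpolation argument lowers the exponent and yields $\sup_{D_i}v\le C\|v\|_{L^2(B)}$.
Finally, $v\le f+\|\xi\|_{L^2}$.
\end{proof}

\begin{lem}\label{mean}
Let $t$ be a weight.
For $y\in D_i$ and $\mu\ge0$, there are functions $\pi^\mu_{i,y}\ge0$, vanishing outside $B_i$ and non-increasing in $\mu$, such that $f(y)=\int\pi^\mu_{i,y}f$ whenever $(H+\mu t)f=0$ on $S$.
For any $w$ as in Lemma~\ref{harn}.2,
\[ \|\pi^0_{i,y}\|_{L^2}\le Cw(y)/[w]_i. \]
\end{lem}

\begin{proof}
On the circle of radius $r\in(2,3)$ about $x_i$, let $\pi^\mu_{i,y}$ be the Poisson kernel of $H+\mu t$ on $B(x_i,r)$ with pole $y$.
Only the last assertion needs proof.
Let $\Gamma_r$ be the Green function of $H$ on $B(x_i,r)$.
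By Hadamard's variational formula, $\partial_r\Gamma_r(y,z)$ is the boundary integral of the product of the Poisson kernels with poles $y$ and $z$.
Hence $\|\pi^0_{i,y}\|_{L^2}^2=(\Gamma_3-\Gamma_2)(y,y)$.
On $B=B(x_i,2)$, the difference $\Gamma_3-\Gamma_2\ge0$ is annihilated by $H$ in each variable.
Applying both parts of Lemma~\ref{harn} in each variable, we get
\[ (\Gamma_3-\Gamma_2)(y,y)\le C\frac{w(y)^2}{[w]_i^2}\|\Gamma_3\|_{L^2(B\times B)}
   \le C\frac{w(y)^2}{[w]_i^2}\iint\Gamma_3\,\nu_i\otimes\nu_i. \]
The last integral is the supremum of $[f]_i^2/Q(f)$ over $H^1_0(B_i)$.
By stability, there is a positive solution of $H\omega=0$ on $B(x_i,4)$, and we normalize $\inf_{B_i}\omega=1$.
Then $\|\omega\|_{L^2(B_i)}\le C$, and therefore
\[ [f]_i^2\le C\int(f/\omega)^2\le C\int\omega^2|\nabla(f/\omega)|^2=CQ(f). \qedhere \]
\end{proof}

\section{Level sets of Green functions}

Let $M$ and $Z$ be as in Proposition~\ref{prop}, and set $R=c_0\log M$.
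The universal constant $c_0\le1$ will be fixed in the proof of Lemma~\ref{decay}, and no constant before that point depends on it.
We take $M_0$ so large that $R$ is large.

We consider weights $t$ with $t_i=\tau$ for $i\in Z$ and write
\[ \|f\|^2=\int tf^2=\sum t_i\int_{B_i}f^2. \]
If $V\ge t$ and $|J|\le M$, then $Q_V$ is positive definite on $H^1_0(U_J)$, and there
\begin{equation}\label{coer}
  2Q_V(f)\ge\int Vf^2\ge\|f\|^2,
\end{equation}
because $V/2\ge V_Z$.
In particular, $H+V$ satisfies the maximum principle on open subsets of $U_J$.
Its Green operators preserve positivity, increase with the domain, and decrease with $V$.
Functions in $H^1_0$ are extended by zero and taken to be quasi-continuous.

Let $G_J$ be the Green operator of $H+t$ on $U_J$.
For $i\in J$, we have
\begin{equation}\label{hbound}
  c\sup\nolimits_{B_i}t\le\|G_J\nu_i\|^2\quad\text{and}\quad t_i\|G_J\nu_i\|^2\le C.
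\end{equation}
Indeed, $G_J\nu_i\ge c$ on $B(x_i,9)$, by comparison with $\Delta_g+C$ on $B(x_i,30)$.
The second inequality follows from $\|G_J\nu_i\|^2\le2[G_J\nu_i]_i$ and $t_i[f]_i^2\le C\|f\|^2$.
Our local density of states is
\[ \delta_i=t_i\max\{\|G_J\nu_i\|^2\mid i\in J,\ |J|\le M^{1/3}\}. \]

\begin{lem}\label{weight}
The weight can be chosen such that $\delta_i=R^{-3}$ for $i\notin Z$ and $R^{-3}\le\delta_i\le C$ for $i\in Z$.
In particular, all $t_i$ are positive.
\end{lem}

\begin{proof}
The $\delta_i$ are continuous on the cube of all $(t_i)_{i\notin Z}$ with $0\le t_i\le\tau$.
We have $\delta_i=0$ if $t_i=0$, and $C\ge\delta_i\ge c>R^{-3}$ if $t_i=\tau$, by \eqref{hbound}.
The Poincar\'e--Miranda theorem applies.
\end{proof}

We fix this weight, and for each $i$ a set $J_i$ realizing the maximum in $\delta_i$.
For the rest of the section we also fix a cell $o$.

We first construct a domain on which the lower bounds $\delta_i\ge R^{-3}$ are effective wherever the Green function of $o$ is not negligible.
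For $J\ni o$ with $|J|\le M$, let $I(J)$ consist of $o$ and the cells $i$ with $\sqrt{t_ot_i}\,[G_J\nu_o]_i>M^{-1/8}$.
By \eqref{hbound}, $|I(J)|\le CM^{1/4}\le M^{1/3}$.
Start with $J=\{o\}$ and repeatedly replace $J$ by the union of the $J_i$ with $i\in I(J)^+$.
These sets increase and have at most $CM^{2/3}\le M$ elements, so the process becomes stationary.
For the final $J$, and for $i\in I(J)^+$, set
\begin{gather*}
  I=I(J),\quad \Omega=U_J,\quad G=G_J,\quad \phi=\sqrt{t_o}\,G\nu_o,\\
  h_i=\|G\nu_i\|,\quad v_i=[\phi]_i/h_i>0.
\end{gather*}
Since $J_i\subseteq J$ for $i\in I^+$, we have
\begin{equation}\label{hv}
  R^{-3}\le t_ih_i^2\le C\quad\text{and}\quad\sum_{i\in I^+}v_i^2\le CR^3\|\phi\|^2.
\end{equation}
By the symmetry of $G$,
\begin{equation}\label{dual}
  h_i=\max\{[G(t\xi)]_i\mid\xi\ge0,\ \|\xi\|=1\}.
\end{equation}

Let $\theta\le1/4$ be a small universal constant and $s_j=\frac12R^{-3/2}\theta^j$.
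Let $j_*$ be the largest integer with $R^{-3/2}s_{j_*}>M^{-1/8}$.
Then $j_*\ge c\log M$.
For $0\le j\le j_*$, set
\[ I_j=\{i\in I^+\mid v_i\ge s_j\},\qquad \partial I_j=I_j^+\setminus I_j,\qquad A_j=\bigcup_{i\in I_j}D_i. \]
By \eqref{hv}, $I_j\subseteq I$.
Moreover, $o\in I_0$, because $h_o^2\le2[G\nu_o]_o$.
Let $\Omega_j$ be the union of those components of $S\setminus\bigcup_{i\notin I_j}D_i$ which meet $A_j$.
The $\Omega_j$ increase with $j$.
Since the $D_i$ cover $T$,
\[ \Omega_j\subseteq U_{I_j},\qquad\bar\Omega_j\subseteq\Omega,\qquad\partial\Omega_j\subseteq\bigcup_{i\in\partial I_j}D_i. \]
If $l\in I$ and $d(x_i,x_l)\le20$, then $v_i\ge cv_l$, by Lemma~\ref{harn}.1 and \eqref{dual}.
Hence, for small $\theta$,
\begin{equation}\label{sep}
  d(x_i,x_l)>20\quad\text{whenever $l\in I_{j-1}$ and $i\notin I_j$}.
\end{equation}
In particular, $B(x_l,19)\subseteq\Omega_j$ for $l\in I_{j-1}$.

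Across a neck, $v_i$ may drop by many levels.
To account for this, let $\ell_i$ be the number of $j$ with $i\in\partial I_j$.
These $j$ form an interval.
Thus, if $\ell_i\ge1$, there is an $l\in I$ with $i\in\{l\}^+$ and $v_i\le4^{1-\ell_i}v_l$.
By \eqref{size} and \eqref{hv},
\begin{equation}\label{jump}
  \sum_{\ell_i>\ell}\ell_i^3v_i^2\le C4^{-\ell}R^3\|\phi\|^2\quad\text{for all $\ell\ge0$}.
\end{equation}

For $j\ge1$, fix a Borel partition of $\partial\Omega_j$ into subsets of the $D_i$, $i\in\partial I_j$.
It splits any measure $q\ge0$ on $\partial\Omega_j$ as $q=\sum q^i$, and we set
\[ \kappa_i(q)=\frac1{v_i}\int\phi\,dq^i. \]
Let $G'_j$ be the Green operator of $H+t$ on $\Omega\setminus A_{j-1}$.

\begin{lem}\label{flux}
We have $\sum_i\kappa_i(q)^2\le C\|G_j'q\|^2\le C\|Gq\|^2$.
\end{lem}

\begin{proof}
Let $i\in\partial I_j$, choose $\xi$ realizing \eqref{dual}, and set $f=G(t\xi)$ and $f'=G_j'(t\xi)$.
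For $l\in I_{j-1}$, the $L^2$-norms of $f$ and $t\xi$ on $B_l$ are at most $Ch_l$, by Lemma~\ref{harn}.1, \eqref{dual}, and \eqref{hbound}.
Lemma~\ref{harn}.2 gives $f\le C\phi/v_l\le C\phi/s_{j-1}$ on $D_l$.
By the maximum principle, $f-f'\le C\phi/s_{j-1}$ on $\Omega$.
Since $v_i<\theta s_{j-1}$, we get
\[ [f']_i\ge(1-C\theta)h_i\ge h_i/2 \]
for small $\theta$.
This fixes $\theta$.
By \eqref{sep}, $f'$ is a supersolution and $\phi$ a solution for $H+t$ on $B(x_i,19)$.
Another application of Lemma~\ref{harn} gives $\phi\le C[\phi]_if'/[f']_i\le Cv_if'$ on $D_i$.
Therefore
\[ \kappa_i(q)\le C\int f'\,dq^i=C\int t\xi\,G_j'q^i\le C\|G'_jq^i\|. \]
The functions $G'_jq^i$ are non-negative, so $\sum_i\|G'_jq^i\|^2\le\|G'_jq\|^2$.
\end{proof}

Now let $V=\sum\beta_it_i1_{B_i}$ with all $\beta_i\ge1$.
For $j\ge1$, let $u$ and $u_j$ be the Dirichlet solutions of $(H+V)u=\sqrt{t_o}\,\nu_o$ on $\Omega$ and $\Omega_j$, respectively.
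Set
\[ e_j=u-u_j,\qquad K_j=(H+V)e_j,\qquad d_j=Q_V(e_j)/\|\phi\|^2. \]
Then $0\le u_j\le u\le\phi$, and $e_j$ minimizes $Q_V$ on $u+H^1_0(\Omega_j)$.
A non-negative solution which vanishes on the boundary extends by zero to a subsolution.
Hence $K_j$ is a non-negative measure on $\partial\Omega_j$.
From $(H+t)u_j\le\sqrt{t_o}\,\nu_o-K_j$, we get $GK_j\le\phi$.
The next lemma is the source of the exponent $3$.

\begin{lem}\label{layer}
Let $a,b,\ell,L$ be positive integers with $\ell\le b$.
\begin{compactenum}[1)]
\item If $L\le j_*$, then $d_L\le C(R/L)^{3/2}$.
\item If $a+b+L\le j_*$ and $\beta_i\ge\beta\ge1$ for all $i\notin I_a$, then
\[ d_{a+b+L}\le C(R/L)^{3/2}\big(d_a^{1/2}+2^{-b/2}R\big)\big(\ell^{3/2}\beta^{-1/2}d_a^{1/2}+2^{-\ell}\big). \]
\end{compactenum}
\end{lem}

\begin{proof}
Let $a'=0$ in case 1) and $a'=a+b$ in case 2), and let $j$ range over $a'<j\le a'+L$.
Let $w_j$ be equal to $0$ on $A_{j-1}$, equal to $u$ outside $\Omega_j$, and a solution of $(H+V)w_j=0$ in between.
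Then $0\le w_j\le u$, and $u-w_j$ is a subsolution on $\Omega\setminus A_{j-1}$.
On this set, $q_j=(H+V)w_j$ is therefore a non-negative measure, carried by $\partial\Omega_j$.

With $z_i=\|u\|_{L^2(B_i)}/h_i$, Lemma~\ref{harn} and \eqref{hv} give
\[ \int u\,dq_j^i\le Cz_i\kappa_i(q_j),\qquad z_i\le Cv_i,\qquad z_i^2\le R^3t_i\int_{B_i}u^2. \]
For $l\ge j$, we have $Q_V(w_j,w_l)=\int w_l\,dq_j$.
If $i\in\partial I_j$, then $w_l$ vanishes on $D_i$ for all but at most $\ell_i+1$ of the indices $l\ge j$.
The average of the $w_j$ lies in $u+H^1_0(\Omega_{a'+L})$.
By the Cauchy--Schwarz inequality and Lemma~\ref{flux}, we conclude that
\begin{equation}\label{xy}
  Q_V(e_{a'+L})\le\frac C{L^2}\sum_j\sum_{i\in\partial I_j}\ell_iz_i\kappa_i(q_j)\le CL^{-3/2}XY,
\end{equation}
where
\[ X=\max_j\|G_j'q_j\|,\qquad Y^2=\sum_{i\in\bigcup_j\partial I_j}\ell_i^3z_i^2. \]

1) We have $Y\le CR^{3/2}\|\phi\|$, by \eqref{jump}.
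Furthermore $X\le\|\phi\|$, since
\[ G'_jq_j=w_j+G_j'((V-t)w_j)\le u+G((V-t)u)=\phi. \]

2) If $i$ occurs in $Y$ and $\ell_i\le\ell$, then $i\notin I_a^+$, since otherwise $\ell_i>b$.
For such $i$, we have $u=e_a$ on $B_i$ and $\beta_i\ge\beta$.
Use \eqref{coer} for these cells and \eqref{jump} for the others to get
\[ Y^2\le CR^3(\ell^3\beta^{-1}d_a+4^{-\ell})\|\phi\|^2. \]
As for $X$, the supersolution $e_a\ge0$ equals $u$ outside $\Omega_j$, so $w_j\le e_a$.
Hence
\[ G_j'q_j\le e_a+G_j'((V-t)e_a)=\big(e_a-G'_j(H+t)e_a\big)+G_j'K_a. \]
The first summand on the right is the $Q_t$-orthogonal projection of $e_a$ to the complement of $H^1_0(\Omega\setminus A_{j-1})$.
By \eqref{coer}, its squared norm is at most $2Q_t(e_a)\le2d_a\|\phi\|^2$.
The second summand is at most $\phi$ and vanishes on $A_{j-1}$.
The cells of $\partial I_a$ outside $I_{j-1}$ have $\ell_i>b$.
Thus \eqref{coer}, \eqref{jump}, and Lemma~\ref{flux} give
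\[ \|G'_jK_a\|^2\le2\int G_j'K_a\,dK_a\le2\sum_{i\in\partial I_a,\,\ell_i>b}v_i\kappa_i(K_a)\le C2^{-b}R^{3/2}\|\phi\|^2. \]
Therefore $X\le C(d_a^{1/2}+2^{-b/2}R)\|\phi\|$, and \eqref{xy} yields the claim.
\end{proof}

We now let the $\beta_i$ grow with the level.
The factor $\beta^{-1/2}$ then allows the successive values of $L$ to decrease geometrically.

\begin{lem}\label{decay}
For a suitable $c_0$, there are $1\le j\le j_*$ and $\beta_i\ge1$, with $\beta_i=1$ for $i\in I_1$, such that
\[ \sum_i\beta_i^6t_i\int_{B_i}u^2\le C\delta_o\qquad\text{and}\qquad\sum_i\kappa_i(K_j)^2\le CR^{-7}\delta_o. \]
\end{lem}

\begin{proof}
Let $\rho=\lceil\log_2R\rceil$ and $b=10\rho$.
With a large universal $C_0$, set
\[ j_0=\lceil C_0R\rceil,\qquad j_{r+1}=j_r+b+\lceil2^{-r/4}C_0R\rceil\quad(0\le r<\rho). \]
The choice of $C_0$ below depends only on the constant in Lemma~\ref{layer}.
Since $j_\rho\le CC_0R$ and $j_*\ge c\log M$, we can then fix $c_0$ so that $j_\rho\le j_*$.

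By Lemma~\ref{layer}.1, we have $d_{j_0}\le1/8$ for all $V$ if $C_0$ is large.
Take first $V=t$.
Then $u=\phi$ and $\|\phi-u_{j_0}\|\le\|\phi\|/2$.
On the other hand, $u_{j_0}\le\sqrt{t_o}\,G_I\nu_o$ and $|I|\le M^{1/3}$.
Hence
\begin{equation}\label{phi}
  \|\phi\|^2\le4\delta_o.
\end{equation}

Now let $\beta_i=2^r$, where $r$ is the number of the sets $I_{j_1},\dots,I_{j_\rho}$ which do not contain $i$.
We claim that $d_{j_r}\le2^{-8r}$ for $0\le r\le\rho$.
Assume this for some $r<\rho$ and apply Lemma~\ref{layer}.2 with $a=j_r$, $\beta=2^r$, and $\ell=5(r+1)$.
Since $2^{-b/2}R\le2^{-4r}$, we get
\[ d_{j_{r+1}}\le CC_0^{-3/2}2^{3r/8}\,2^{-8r}\big((r+1)^{3/2}2^{-r/2}+2^{-r}\big)\le2^{-8(r+1)} \]
for large $C_0$.
This proves the claim.

Consider the sum of the terms $t_i\int_{B_i}u^2$ with $\beta_i=2^r$.
For $r=0$, it is at most $\|\phi\|^2$.
For $r\ge1$, the cells outside $I^+_{j_{r-1}}$ contribute at most $\|e_{j_{r-1}}\|^2\le C2^{-8r}\|\phi\|^2$.
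The others have $\ell_i>b$ and contribute at most $Cv_i^2$ each, by \eqref{hv}.
By \eqref{jump}, their total is at most $C4^{-b}R^3\|\phi\|^2\le C2^{-8r}\|\phi\|^2$.
Together with \eqref{phi}, this proves the first inequality.

Let $j=j_\rho$.
Since $\beta_i\le2R$, \eqref{coer} gives $Q_V\le CRQ_t$ on $H^1_0(\Omega)$.
Hence
\[ \|GK_j\|^2\le2Q_t(GK_j)=2\sup_f\frac{Q_V(e_j,f)^2}{Q_t(f)}\le CR\,Q_V(e_j)\le CR^{-7}\delta_o. \]
The second inequality now follows from Lemma~\ref{flux}.
\end{proof}

\section{End of proof of Theorem~\ref{count}}\label{secend}

\begin{proof}[Proof of Proposition~\ref{prop}]
Keep the weight from Lemma~\ref{weight}.
By Lemma~\ref{ims}.1, $Q_{\mu t}$ is positive definite on $H^1(S)$ for large $\mu$, and $\|\cdot\|^2$ is a compact form with respect to it.
Now $N=N(\lambda)$ is the maximal dimension of a subspace on which $Q\le0$.
The spectral theorem therefore yields $f_1,\dots,f_N$, orthonormal for $\|\cdot\|$, such that
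\[ (H+\mu_\alpha t)f_\alpha=0,\qquad0\le\mu_1\le\dots\le\mu_N. \]
Set $N_o=t_o\int_{B_o}\sum_\alpha f_\alpha^2$ and $N_*=\max_oN_o$.
Then $N=\sum_oN_o$.
By Lemma~\ref{weight}, it suffices to show that $N_o\le C\delta_o$.
For functions $\xi$ which vanish where $t$ does, Bessel's inequality reads
\[ \sum_\alpha\Big(\int\xi f_\alpha\Big)^2\le\|\xi\|_*^2:=\int\xi^2/t. \]

Fix $o$, let $j$ and $V=\sum\beta_it_i1_{B_i}$ be as in Lemma~\ref{decay}, and set
\[ V_\mu=\sum\max\{\beta_i+1,\mu\}\,t_i1_{B_i}\qquad(\mu\ge0). \]
For $y\in B_o$, let $\psi_y$ and $\omega_y$ be the Green function and the harmonic measure of $H+V$ on $\Omega_j$ with pole $y$.
Let $\psi_y^\mu\le\psi_y$ and $\omega_y^\mu\le\omega_y$ be those of $H+V_\mu$.
For a measure $q$ on $\partial\Omega_j$, write $\Pi^\mu q=\sum_i\int\pi^\mu_{i,z}\,dq^i(z)$.
By Green's formula and Lemma~\ref{mean}, any solution of $(H+\mu t)f=0$ satisfies
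\begin{equation}\label{repr}
  f(y)=\int\Phi^\mu_yf+\int\Psi^\mu_yf,
\end{equation}
where $\Phi_y^\mu=(V_\mu-\mu t)\psi^\mu_y$ and $\Psi_y^\mu=\Pi^\mu\omega^\mu_y$.
Both kernels depend on $\mu$, so Bessel's inequality does not apply to them directly.

The first kernel vanishes for large $\mu$.
Since $0\le\partial_\mu V_\mu\le t\le V_\mu-V$, the resolvent identity gives $0\le-\partial_\mu\psi_y^\mu\le\psi_y-\psi_y^\mu$.
Hence
\[ |\partial_\mu\Phi_y^\mu|\le3\psi_y\sum_{\beta_i+1>\mu}\beta_it_i1_{B_i},\qquad
   \|\partial_\mu\Phi^\mu_y\|_*^2\le\frac C{(1+\mu)^4}\sum_i\beta_i^6t_i\int_{B_i}\psi_y^2 \]
for almost all $\mu$.
By the inequalities of Minkowski and Bessel,
\begin{equation}\label{first}
  \sum_\alpha\Big(\int\Phi_y^{\mu_\alpha}f_\alpha\Big)^2
  \le\Big(\int_0^\infty\|\partial_\mu\Phi^\mu_y\|_*\,d\mu\Big)^2
  \le C\sum_i\beta_i^6t_i\int_{B_i}\psi_y^2.
\end{equation}
The second kernel is non-increasing in $\mu$ and lies between $0$ and $\Pi^0\omega_y$.
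It vanishes outside $E=\bigcup_{i\in I^+}B_i$, and $\sum_\alpha\|1_Ef_\alpha\|^2\le CMN_*$.
Lemma~\ref{rm}, applied to the functions $\Psi_y^{\mu_\alpha}/t$ and the norm $\|\cdot\|$, gives
\begin{equation}\label{second}
  \sum_\alpha\Big(\int\Psi_y^{\mu_\alpha}f_\alpha\Big)^2\le CR^2\log^2(2+N_*)\,\|\Pi^0\omega_y\|_*^2.
\end{equation}

It remains to integrate over $y$.
By \eqref{sep}, $B(x_o,10)\subseteq\Omega_j$ and $V=t$ on this ball.
For fixed $z$, the functions $y\mapsto\psi_y(z)$ and $y\mapsto\Pi^0\omega_y(z)$ are thus non-negative supersolutions for $H+t$ there.
Their means over $D_o$ are $u_j(z)/\sqrt{t_o}$ and $\Pi^0K_j(z)/\sqrt{t_o}$.
By Lemma~\ref{harn}.1,
\[ t_o\int_{B_o}\psi_y(z)^2\,dy\le Cu(z)^2,\qquad t_o\int_{B_o}\Pi^0\omega_y(z)^2\,dy\le C\,\Pi^0K_j(z)^2. \]
Furthermore, Lemma~\ref{mean} with $w=\phi$, \eqref{hv}, and Lemma~\ref{decay} yield
\[ \|\Pi^0K_j\|_*^2\le\sum_i\frac1{t_i}\Big(\int\|\pi^0_{i,z}\|_{L^2}\,dK_j^i(z)\Big)^2
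   \le C\sum_i\frac{\kappa_i(K_j)^2}{t_ih_i^2}\le CR^{-4}\delta_o. \]
Combining these estimates with \eqref{repr}--\eqref{second} and Lemma~\ref{decay}, we arrive at
\[ N_o\le C\delta_o\log^2(2+N_*)\quad\text{for all $o$}. \]
Since $\delta_o\le C$, this implies first that $N_*\le C$ and then that $N_o\le C\delta_o$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{count} and \ref{main}.1]
Recall that $m\le C(n+p)$.
If $ck\ge M_0$, with $c$ as in Lemma~\ref{ims}.2, apply Proposition~\ref{prop} with $M=ck$ and the set $Z$ from that lemma.
Otherwise $k\le C$.
Then we apply it with $M=M_0$ and the set of all cells and get $N(\lambda)\le Cm$.
This proves Theorem~\ref{count}.
Its case $\lambda=\Lambda_k(S)$ is Theorem~\ref{main}.1.
\end{proof}

\section{Surfaces modelled on graphs}

We use a variant of the constructions in \cite{Bu,CC}.
Let $X$ be a finite connected graph with positive vertex weights $m_v$ and edge weights $c_{uv}$.
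Let $\lambda_j(X)$ be the eigenvalues associated with the Rayleigh quotient $\sum c_{uv}(a_u-a_v)^2/\sum m_va_v^2$.

For each vertex $v$, take a \emph{block}: a compact connected surface of area $m_v$ which contains a handle and has one boundary circle of length $1$, with a flat collar, for each edge at $v$.
Join the blocks by flat cylinders $[0,L/c_{uv}]\times\mathbb R/\mathbb Z$.
Multiply the metric of each cylinder by a positive function of the first coordinate, equal to $1$ near the ends, so that its area becomes at most $1/L$.
Call the resulting Riemannian surface $S_L$.

\begin{lem}\label{model}
Let $k\ge1$.
\begin{compactenum}[1)]
\item We have $\lambda_j(S_L)\le\lambda_j(X)/L$.
\item If $P_k(\lambda/L)\ge q$ on $S_L$ for arbitrarily large $L$, then there are $q$ non-zero functions on $X$ with Rayleigh quotients at most $\lambda$ and disjoint supports, each of at most $k$ vertices.
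\end{compactenum}
\end{lem}

\begin{proof}
1) Use test functions which are constant on the blocks and linear on the cylinders.

2) Let $f_L$ be the normalized ground state of one of the $q$ subsurfaces, say $F_L$.
Its energy is less than $\lambda/L$.
Along a subsequence, $f_L$ converges in $H^1$ on each block to a constant $a_v$.
The integrals of $f_L^2$ over the circles $\{s\}\times\mathbb R/\mathbb Z$ are uniformly bounded, so the mass of $f_L$ on the cylinders tends to $0$.
Hence $\sum m_va_v^2=1$.
The energy on a cylinder is at least $c_{uv}/L$ times the squared difference of the means over its ends.
Thus $\sum c_{uv}(a_u-a_v)^2\le\lambda$.

In the handle of each block, fix two annuli whose cores cross once.
If $a_v\ne0$ and $L$ is large, Fubini's theorem gives a parallel circle in each of the two annuli on which $f_L$ does not vanish.
These circles lie in $F_L$.
By their intersection numbers, $2|\operatorname{supp}a|\le b_1(F_L)\le k+1$, and disjoint subsurfaces lead to disjoint supports.
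\end{proof}

The examples for Theorem~\ref{main}.2 use the edge of the spectrum of the cubic tree, as do related examples in \cite{MRS}.

\begin{proof}[Proof of Theorem~\ref{main}.2]
Let $r$ be the least even integer with $2^{r/2}>k$, and let $\nu$ be the even integer with $1\le n-3\nu\le6$.
Then $\nu\ge2^{12r+2}$.
By \cite{ES}, there are cubic graphs of girth at least $\gamma$ of every even order $\ge2^{\gamma+1}$.
So let $X$ be a cubic graph with $\nu$ vertices and girth greater than $12r$.
We may assume that $X$ is connected: switching the ends of two edges which lie on cycles in different components joins these and does not decrease the girth.
Let all weights be $1$.
Take tori with three holes as blocks, and add handles or cross caps to one of them so that $S_L$ is diffeomorphic to $S$.

Let $A$ be the adjacency matrix of $X$, and let $\mathsf U_s$ be the Chebyshev polynomials of the second kind.
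The entries of $2^{r/2}\mathsf U_r(A/\sqrt8)$ count the non-backtracking walks of lengths $r,r-2,\dots,0$; see \cite[Section 1.4]{DSV}.
By the condition on the girth, they are $0$ or $1$.
For a unit vector $a$ supported on at most $k$ vertices, we get $\langle\mathsf U_r(A/\sqrt8)a,a\rangle\le2^{-r/2}k<1$.
Since $r$ is even, $\mathsf U_r$ lies above its tangent at $1$ on the whole real line:
\[ \mathsf U_r(x)\ge r+1-\tfrac13r(r+1)(r+2)(1-x). \]
It follows that $\langle Aa,a\rangle<\sqrt8(1-r^{-2})$.
With $\lambda=3-\sqrt8(1-r^{-2})$, Lemma~\ref{model}.2 shows that $\Lambda_k(S_L)\ge\lambda/L$ for large $L$.
By Lemma~\ref{model}.1, it remains to find $c\nu/r^3$ eigenvalues of $A/\sqrt8$ above $1-r^{-2}$.

Let $s=6r$.
The eigenvalue distribution of $A/\sqrt8$ has the same moments up to order $2s$ as the corresponding spectral measure of the cubic tree.
Its orthonormal polynomials up to degree $s$ are therefore $p_0=1$ and $p_i=\sqrt{2/3}\,(\mathsf U_i-\frac12\mathsf U_{i-2})$, where $\mathsf U_{-1}=0$.
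The sign of $p_s(\cos\vartheta)$ alternates at $(s+1)\vartheta=\pi/2,3\pi/2,5\pi/2$.
Hence the two largest zeros $\xi_2<\xi_1<1$ of $p_s$ exceed $1-r^{-2}$.
By the Chebyshev--Markov--Stieltjes inequality \cite[Section 3.41]{Sz}, the interval $(\xi_2,\infty)$ has mass at least $(\sum_{i<s}p_i(\xi_1)^2)^{-1}$.
This is at least $c/r^3$, since $|p_i|\le2(i+1)$ on $[-1,1]$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{graph}]
Let $A$ be the adjacency matrix and $w>0$ its Perron vector, with eigenvalue $\rho$.
For $m_v=w_v^2$ and $c_{uv}=w_uw_v$, the $\lambda_j(X)$ are the eigenvalues of $\rho-A$.
With blocks of genus one, we have $\nu\le-\chi(S_L)\le d\nu$.
Let $k=\lfloor\nu^{1/3}\rfloor$ and $\lambda=\lambda_1(X)$.
Any two of the supports in Lemma~\ref{model}.2 are at distance at most $3$.
Otherwise their $1$-neighborhoods would be disjoint and non-adjacent, and each would carry a function with Rayleigh quotient $<\lambda_1(X)$, by the Perron--Frobenius theorem.
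Hence $P_k(\lambda/L)\le(d+1)^3k$ for large $L$.
Now apply Theorem~\ref{count} and Lemma~\ref{model}.1.
\end{proof}

\appendix
\section{On Bessel's inequality for monotone families}

The following lemma is proved by the dyadic argument of Rademacher and Menshov.

\begin{lem}\label{rm}
Let $\xi\ge\xi_1\ge\dots\ge\xi_N\ge0$ be square integrable functions on a measure space which vanish outside a set $E$.
Let $f_1,\dots,f_N$ be orthonormal with $\sum\|1_Ef_\alpha\|^2\le B$.
Then
\[ \sum\langle\xi_\alpha,f_\alpha\rangle^2\le C\log^2(2+B)\,\|\xi\|^2. \]
\end{lem}

\begin{proof}
Assume that $\|\xi\|=1$.
Join $0,\xi_N,\dots,\xi_1,\xi$ by segments and parametrize the resulting path $\gamma$ so that $\|\gamma(s)\|^2=s$.
Since $\gamma$ is pointwise non-negative and non-decreasing, $\|\gamma(s)-\gamma(s')\|^2\le|s-s'|$.
Write $\xi_\alpha=\gamma(s_\alpha)$ and $\xi_{\alpha,l}=\gamma(2^{-l}\lfloor2^ls_\alpha\rfloor)$ for $l\ge0$, and set $\xi_{\alpha,-1}=0$.
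For fixed $l$, the differences $\xi_{\alpha,l}-\xi_{\alpha,l-1}$ take at most $2^l$ non-zero values, each of squared norm at most $2^{-l}$.
Bessel's inequality for each of these values gives
\[ \sum_\alpha\langle\xi_{\alpha,l}-\xi_{\alpha,l-1},f_\alpha\rangle^2\le1. \]
Moreover, $\sum_\alpha\langle\xi_\alpha-\xi_{\alpha,q},f_\alpha\rangle^2\le2^{-q}B\le1$ for $q=\lceil\log_2(2+B)\rceil$.
By the triangle inequality, the sum in the assertion is at most $(q+2)^2$.
\end{proof}

\end{document}
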